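\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\newcommand{\matc}{\mathcal{C}}
\newcommand{\matd}{\mathcal{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eqdef}{\stackrel{\triangle}{=}}
\newcommand{\Bino}{\mathrm{Bino}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Improved upper bounds on list-decoding radius\\ of binary codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the rate of binary codes that have at most $L$ codewords in every Hamming ball of a given relative radius. For every $L\ge3$ and every rate in $(0,1)$ the bound is strictly better than those of Blinovsky (1986) and Polyanskiy (2016). It is obtained by selecting codewords one at a time, with a linear-programming step at each selection, and comparing the outcome with P\'olya's urn. It follows that the rate-radius tradeoff has zero slope at zero rate for even $L$ as well as odd. The same tools show that at gap $\epsilon$ from capacity the list size must be $\Omega(\log^2\frac1\epsilon)$, where $\Omega(\log\frac1\epsilon)$ was known, and that the optimal list size for average-radius decoding is $\Theta(1/\epsilon)$.
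\end{abstract}

\section{Main results and discussion}

A list decoder, in the sense of Elias and Wozencraft~\cite{PE57,JW58}, may answer with up to $L$ candidate codewords. The largest rate at which it can withstand a given fraction of adversarial bit flips is not known for any $L$. This paper improves the converse bounds for each fixed $L\ge3$, and also in the limit $L\to\infty$.

We begin with notation and earlier results. Logarithms are binary, $\bar x\eqdef1-x$, and $h(\cdot)$ and $D(\cdot\|\cdot)$ are the binary entropy and divergence. The Hamming weight is $|\cdot|$, and $S^n_w$ is the set of words of weight $w$ in $\FF_2^n$. For a code $\matc\subset\FF_2^n$ put
$$ \tau_L(\matc)\eqdef\frac1n\Big(\min_{S\subset\matc,\,|S|=L+1}\rad(S)-1\Big),\qquad \rad(S)\eqdef\min_{y\in\FF_2^n}\max_{x\in S}|x-y|, $$
and let
$$ \tau_L^*(R)\eqdef\limsup_{n\to\infty}\max_{|\matc|\ge2^{nR}}\tau_L(\matc),\qquad
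R_L^*(\tau)\eqdef\limsup_{n\to\infty}\max_{\tau_L(\matc)\ge\tau}\frac1n\log|\matc| . $$
Replacing the maximum over $x\in S$ by the average defines the average-radius tradeoffs $\tau_L^{av}(R)$ and $R_L^{av}(\tau)$. We write $\delta_{GV}(R)=h^{-1}(1-R)\in[0,\frac12]$.

The following converse bounds are known.
\begin{itemize}
\item List size $L=1$: McEliece, Rodemich, Rumsey and Welch (MRRW)~\cite{MRRW77} proved $2\tau_1^*(R)\le\delta_{LP2}(R)$, where
\begin{equation}\label{eq:lp2}
\delta_{LP2}(R)\eqdef\inf_{\substack{0<\beta<\alpha\le1/2\\ 1-h(\alpha)+h(\beta)<R}}2\Delta(\alpha,\beta),\qquad
\Delta(\alpha,\beta)\eqdef\frac{\alpha\bar\alpha-\beta\bar\beta}{1+2\sqrt{\beta\bar\beta}} .
\end{equation}
This was improved in 2026~\cite{OAI26,AG26}, and the exact exponent of Delsarte's program was found in~\cite{Sal26}.

\item List size $L=2$: Ashikhmin, Barg and Litsyn~\cite{ABL00} obtained a bound by using linear programming to find a codeword with many close neighbors.

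\item Any list size: Blinovsky~\cite{Bli86} proved
\begin{equation}\label{eq:blin}
\tau_L^*(R)\le p_L(\delta_{GV}(R)),\qquad
p_L(\nu)\eqdef\frac{\EE\min(W,L+1-W)}{L+1}=\sum_{i=1}^{\lceil L/2\rceil}\frac1i\binom{2i-2}{i-1}(\nu\bar\nu)^i,
\end{equation}
where $W\sim\Bino(L+1,\nu)$. He also showed that the zero-rate radius is $\tau_L^0\eqdef p_L(\frac12)$.

\item Odd $L\ge3$ and small rates: \eqref{eq:blin} was improved by Polyanskiy~\cite[Theorem 1]{YP16}. His bound is valid for all $L\ge2$ and can be put as follows. Fix $\beta\in[0,\frac12]$ with $h(\beta)\le R$. For $0\le\xi\le\delta_\beta\eqdef\frac12-\sqrt{\beta\bar\beta}$ let
$$ E_\beta(\xi)\eqdef\xi\log(1-\omega)+\bar\xi\log(1+\omega)-\beta\log\omega,\qquad
r_\beta(\xi)\eqdef\min\{h(\xi),\,R+h(\beta)-2E_\beta(\xi)\}, $$
where $\omega$ is the smaller root of $\bar\beta\omega^2-(1-2\xi)\omega+\beta$, and $E_0=0$. Let $\Lambda_{\xi,\rho}$ equal $\xi+\rho\bar\xi$ with probability $\xi$ and $\xi\bar\rho$ otherwise, and let $\rho(\xi)\in[0,1]$ solve $h(\xi)-\EE h(\Lambda_{\xi,\rho})=r_\beta(\xi)$. Then%
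\footnote{In~\cite{YP16} the parameters are $\xi_0=\xi$ and $\xi_1=2\xi\bar\xi\bar\rho$. We truncate $r_\beta$ at $h(\xi)$ so that $\rho(\xi)$ always exists. This does not change $P_\beta$: a truncated $\xi$ contributes $\xi/2$, while $\xi=\delta_\beta$ is not truncated and contributes at least $\delta_\beta/2$.}
\begin{equation}\label{eq:pol}
\tau_L^*(R)\le P_\beta\eqdef\max_{0\le\xi\le\delta_\beta}\max_j\EE g_j(\Lambda_{\xi,\rho(\xi)}),\qquad
g_j(\nu)\eqdef\frac{\EE\min(W,L+j-W)}{L+j},
\end{equation}
where $W\sim\Bino(L,\nu)$. Here and below the index of $g_j$ ranges over $0$ and the integers in $[0,L]$ of the same parity as $L$.

\item List size $L\to\infty$: random coding gives $1-h(\tau)-R_L^*(\tau)\le\frac1{L+1}$, while \eqref{eq:blin} bounds this gap from below by $2^{-\Theta(L)}$. For the average radius, Guruswami and Narayanan~\cite{GN14} showed that the gap lies between $\Omega(L^{-2})$ and $\frac1{L+1}$. These are still the best lower bounds on the two gaps according to~\cite{GLS26}.
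\end{itemize}

Our main bound replaces the binomial distributions in \eqref{eq:blin} and \eqref{eq:pol} by beta-binomial ones, at a price in rate. For $\lambda\in[0,1]$ and $\eta\in[0,1)$ let
$$ B_{\lambda,\eta}\sim\mathrm{Beta}(\lambda\bar\eta/\eta,\ \bar\lambda\bar\eta/\eta), $$
with $B_{\lambda,\eta}=\lambda$ if $\eta\lambda\bar\lambda=0$. This variable has mean $\lambda$ and variance $\eta\lambda\bar\lambda$. For a random $\Lambda$, the variable $B_{\Lambda,\eta}$ is drawn conditionally on $\Lambda$. To express the price, put
\begin{equation}\label{eq:chi}
\chi(\lambda,\eta)\eqdef h(\beta'),\quad\text{where }\beta'\in[0,\min(\lambda,\bar\lambda)]\text{ solves }\Delta(\lambda,\beta')=\bar\eta\lambda\bar\lambda,
\end{equation}
and
\begin{equation}\label{eq:etak}
\chi_m(\lambda,\eta)\eqdef\sum_{k=1}^m\chi(\lambda,\eta_k),\qquad \eta_k\eqdef\frac{\eta}{1+(k-1)\eta}.
\end{equation}

\begin{theorem}\label{th:main}
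Let $L\ge1$ and $0<R<1$.

(a) If $\lambda\in(0,\frac12]$ and $\eta\in[0,1)$ satisfy $1-h(\lambda)+\chi_L(\lambda,\eta)\le R$, then
\begin{equation}\label{eq:maina}
\tau_L^*(R)\le\EE p_L(B_{\lambda,\eta})
=\sum_{i=1}^{\lceil L/2\rceil}\frac1i\binom{2i-2}{i-1}\prod_{k=0}^{i-1}\frac{(\bar\eta\lambda+k\eta)(\bar\eta\bar\lambda+k\eta)}{(\bar\eta+2k\eta)(1+2k\eta)} .
\end{equation}

(b) If $L\ge2$, $\beta\in[0,\frac12]$ and $h(\beta)\le R$, then
\begin{equation}\label{eq:mainb}
\tau_L^*(R)\le\sup_{0\le\xi\le\delta_\beta}\ \inf_{\Lambda,\eta}\ \max_j\EE g_j(B_{\Lambda,\eta}).
\end{equation}
The infimum is over $\eta\in[0,1)$ and finitely-valued random variables $\Lambda\in[0,1]$ with
\begin{equation}\label{eq:budget}
\EE\Lambda=\xi,\qquad h(\xi)-\EE h(\Lambda)+\EE\chi_{L-1}(\Lambda,\eta)\le r_\beta(\xi).
\end{equation}
\end{theorem}

Part (a) is the second MRRW bound when $L=1$, and it is \eqref{eq:blin} when $\eta=0$. Part (b) gives \eqref{eq:pol} for the choice $\eta=0$, $\Lambda=\Lambda_{\xi,\rho(\xi)}$. A small positive $\eta$ always does better:

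\begin{corollary}\label{th:strict}
For every $L\ge3$ and every $0<R<1$, Theorem~\ref{th:main} gives an upper bound on $\tau_L^*(R)$ that is strictly smaller than both $p_L(\delta_{GV}(R))$ and $\inf_\beta P_\beta$.
\end{corollary}

\begin{table}[t]
\caption{Sample rate-radius pairs from Theorem~\ref{th:main}(a) (parameters not optimized)}\label{tab:comp}
\centering
\begin{tabular}{c|cc|c|cc}
$L$ & $\lambda$ & $\eta$ & radius & rate from \eqref{eq:blin} & rate from \eqref{eq:maina}\\ \hline
4 & 0.5 & 1/100 & 0.30877 & 0.0072 & 0.0016\\
4 & 0.5 & 1/30 & 0.30020 & 0.0239 & 0.0135\\
4 & 0.3 & 1/30 & 0.24528 & 0.1379 & 0.1321\\
3 & 0.1 & 1/100 & 0.09759 & 0.5327 & 0.5322
\end{tabular}
\end{table}

Table~\ref{tab:comp} gives some values. Near zero rate and for even $L\ge4$ the improvement is in the order of magnitude. The slope of $R_L^*$ at $\tau_L^0$ was shown in~\cite{YP16} to vanish for odd $L$, and it is explained there why the argument fails for even $L$. We settle the remaining case.

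\begin{corollary}\label{th:slope}
Fix any $L\ge1$, and let $\ell=\lceil L/2\rceil$ and $c_L=\frac\ell2\binom{2\ell}{\ell}4^{-\ell}$. As $\epsilon\to0$,
\begin{equation}\label{eq:slope}
R_L^*(\tau_L^0-\epsilon)\le(L+o(1))\,\frac{\epsilon^2}{2c_L^2}\log\frac1\epsilon .
\end{equation}
In particular, $R_L^*$ has zero slope at $\tau_L^0$ for every $L$.
\end{corollary}

For odd $L$, \cite[Corollary 3]{YP16} gives \eqref{eq:slope} with $(L+1)^2/4$ in place of the leading factor $L$.

The next two theorems concern large lists.

\begin{theorem}\label{th:large}
For every $\tau\in(0,\frac12)$ there is $c=c(\tau)>0$ such that for all $L\ge1$
$$ R_L^*(\tau)\le1-h(\tau)-\frac{c}{\sqrt L}\,\tau^{2\sqrt L}. $$
Hence codes of rate $1-h(\tau)-\epsilon$ need lists of size $L\ge(\frac14-o(1))\big(\log_{1/\tau}\frac1\epsilon\big)^2$ as $\epsilon\to0$.
\end{theorem}

\begin{theorem}\label{th:avg}
Let $L\ge1$, $0<R<1$ and $\lambda_0=\delta_{GV}(R)$. Then
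\begin{equation}\label{eq:avg}
\tau_L^{av}(R)\le\lambda_0-\frac{2\lambda_0\bar\lambda_0-\delta_{LP2}(R)}{(1-2\lambda_0)(L+1)},
\end{equation}
and the numerator is positive. Consequently, for every $\tau\in(0,\frac12)$ there is $c=c(\tau)>0$ such that for all $L$
\begin{equation}\label{eq:avg2}
\frac{c}{L+1}\le1-h(\tau)-R_L^{av}(\tau)\le\frac1{L+1}.
\end{equation}
\end{theorem}

The right inequality in \eqref{eq:avg2} is the random-coding bound of~\cite{GN14}. The left one shows that the optimal average-radius list size at gap $\epsilon$ from capacity is $\Theta(1/\epsilon)$. For binary codes this answers a question left open in~\cite{GN14} and restated in~\cite{GLS26}.

We add some remarks on what remains open.
\begin{enumerate}
\item We have not proved the analogue of \eqref{eq:avg2} for $R_L^*$, so the optimal ordinary list size is only known to lie between $\Omega(\log^2\frac1\epsilon)$ and $O(\frac1\epsilon)$. Section~\ref{sec:limit} gives evidence that selecting codewords one at a time cannot go beyond $\log^2\frac1\epsilon$.

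\item Random coding~\cite{Bli86} gives $R_L^*(\tau_L^0-\epsilon)=\Omega(\epsilon^2)$, so the exponent $2$ in \eqref{eq:slope} is exact. Removing the logarithm, for any one $L$, would also close the long-standing logarithmic gap for $\epsilon$-balanced linear codes. Indeed, take a linear code of rate $R$ with nonzero weights in $(1\pm\epsilon)\frac n2$. A greedy choice gives a subset of rate $R/L$ in which any $L+1$ words are linearly independent. Their joint type is $O(\epsilon)$-close to uniform, so $R\le LR_L^*(\tau_L^0-O(\epsilon))$.

\item We use only the classical MRRW polynomials, and claim no improvement for $L\le2$.
\end{enumerate}

Finally, we compare the proofs informally. Blinovsky spends the whole rate on the Elias--Bassalygo reduction and then takes $L+1$ codewords that look independent. The proof in~\cite{YP16}, following~\cite{ABL00}, first uses linear programming to find one codeword that is unusually close to many others. The remaining $L$ codewords still look independent, and since $p_{L-1}=p_L$ for even $L$, they alone can cancel the gain. We apply linear programming at every selection, which makes all pairs in the list positively correlated. A correlation $\eta$ costs $O(\eta^2\log\frac1\eta)$ in rate and reduces the radius by $\Omega(\eta)$, so a little of it always pays. The difficulty is that the codewords already selected cut the coordinates into blocks, and the correlation must be produced on all blocks at once. This is done in Lemma~\ref{th:pick}.

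\section{Proofs}

Below, a code is a sequence of codes indexed by an infinite set of blocklengths. It has rate at least $r$ if its size is at least $2^{nr-o(n)}$. We pass to subsequences without notice, so that all bounded quantities under discussion converge. The joint type of $x_1,\ldots,x_m\in\FF_2^n$ is the law of $(x_1(i),\ldots,x_m(i))$ for a uniformly random coordinate $i$. We put $\phi(s)=\min(s,1-s)$, a concave function on $\mathbb R$.

\subsection{Proof of Theorem~\ref{th:main}}

Both parts rest on the following statement about constant-weight codes.

\begin{lemma}\label{th:key}
Let $m\ge2$ and $\eta\in[0,1)$, and let $\Lambda\in[0,1]$ be finitely-valued with mean $\xi$. Suppose that $w/n\to\xi$ and that $\matd\subset S_w^n$ has rate at least
$$ r>h(\xi)-\EE h(\Lambda)+\EE\chi_{m-1}(\Lambda,\eta). $$
Then there are distinct $x_1,\ldots,x_m\in\matd$ whose joint type converges to the law of a vector $X$ such that
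\begin{equation}\label{eq:key}
\EE\phi\Big(\sum_ku_kX_k\Big)\le\EE\phi\Big(\sum_ku_kZ_k\Big)\qquad\text{for all }u_1,\ldots,u_m\ge0 .
\end{equation}
Here $Z_1,\ldots,Z_m$ are i.i.d.\ Bernoulli$(B_{\Lambda,\eta})$ given $B_{\Lambda,\eta}$.
\end{lemma}

We also need the minimax description of the radius used in~\cite{YP16,ABP19}. If the joint type of $x_1,\ldots,x_m$ converges to the law of $X$, then
\begin{equation}\label{eq:minimax}
\frac1n\rad(x_1,\ldots,x_m)\le\max_u\EE\phi\Big(\sum_ku_kX_k\Big)+o(1),
\end{equation}
where $u$ ranges over probability vectors. To see this, take $q:\{0,1\}^m\to[0,1]$, and let the center have a fraction $q(v)$ of ones (up to rounding) among the coordinates with pattern $v$. Its relative distance to $x_k$ tends to $\EE[X_k+(1-2X_k)q(X)]$, which is affine in $q$. Exchanging $\min_q$ with $\max_u$ and minimizing over each $q(v)$ gives \eqref{eq:minimax}.

It is enough to prove the bounds of the theorem for codes of rate at least $R'$ with $R'>R$. Indeed, let $\matc$ have rate at least $R$ and $\tau_L(\matc)\to\tau>0$, and delete $\lfloor\gamma n\rfloor$ coordinates, where $0<\gamma<\tau$. This map is at most $L$-to-one on $\matc$. The image has rate at least $R/\bar\gamma$ and radius at least $\tau-\gamma-o(1)$, and $\gamma$ can be taken arbitrarily small.

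(a) Some translate of the code meets $S^n_{\lfloor\lambda n\rfloor}$ in a set of rate at least $R'-1+h(\lambda)>\chi_L(\lambda,\eta)$. Apply Lemma~\ref{th:key} with $m=L+1$ and $\Lambda=\lambda$. The right side of \eqref{eq:key} is concave and symmetric in $u$. Its maximum over probability vectors is therefore attained at the uniform one, where it equals $\EE p_L(B_{\lambda,\eta})$. Now \eqref{eq:minimax} gives the inequality in \eqref{eq:maina}. The equality follows from \eqref{eq:blin} and the moments of the beta distribution.

(b) We use the theorem of Kalai and Linial~\cite[Proposition 3.2]{KL95}, in the form given in~\cite[Section II-A]{YP16}. It says that if a code has rate at least $R'>h(\beta)$, then for some $\xi\in[0,\delta_\beta]$ there is a sphere of radius $\xi n+o(n)$, centered at a codeword, that contains a subcode of rate at least $R'+h(\beta)-2E_\beta(\xi)$. Translate that codeword to $0$.

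For any $\Lambda,\eta$ satisfying \eqref{eq:budget}, Lemma~\ref{th:key} applies to the subcode with $m=L$. By \eqref{eq:minimax}, \eqref{eq:key} and the same symmetrization as in (a),
$$ \frac1n\rad(0,x_1,\ldots,x_L)\le\max_{0\le u\le1/L}\EE\phi\big(u(Z_1+\cdots+Z_L)\big)+o(1). $$
The function under the maximum is piecewise linear and vanishes at $u=0$. Its break points and the right endpoint are among the points $u=\frac1{L+j}$, where it equals $\EE g_j(B_{\Lambda,\eta})$. This proves \eqref{eq:mainb}.\qed

\subsection{Proof of Lemma~\ref{th:key}}

For $x,x'\in S_w^n$ let $d(x,x')=\frac12|x-x'|$. Let $\mu(d)=\binom wd\binom{n-w}d/\binom nw$ be its distribution for a uniformly random pair. We call a function $F(d)$ positive definite (p.d.) if the matrix $F(d(x,x'))$ is positive semidefinite. Sums and products of p.d.\ functions are p.d.

We use the following facts from~\cite{Del73,MRRW77}. For $w\le n/2$, let $Q_0=1,Q_1,\ldots,Q_w$ be the orthonormal (Hahn) polynomials of $\mu$, with $Q_k(0)>0$. Each $Q_k$ is p.d., and $Q_k(0)^2=\binom nk-\binom n{k-1}$. If $w/n\to\lambda$ and $k/n\to\beta\in(0,\lambda)$, then the smallest zero of $Q_k$ is at most $n\Delta(\lambda,\beta)+o(n)$. The next lemma restates the MRRW construction.

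\begin{lemma}\label{th:kernel}
Let $w/n\to\lambda$, and let $\beta=0$ or $0<\beta<\min(\lambda,\bar\lambda)$. There are $a\in[0,n]$ and a function $F\ge0$ such that $F-1$ and $(a-d)F$ are p.d.\ and
$$ \sum_d\mu(d)F(d)=1,\qquad\max F\le2^{nh(\beta)},\qquad a\le n\Delta(\lambda,\beta)+o(n). $$
\end{lemma}
\begin{proof}
For $\beta=0$ take $F=1$ and $a=w(n-w)/n$. Then $a-d(x,x')$ is the real inner product of $x-\frac wn\mathbf 1$ and $x'-\frac wn\mathbf 1$.

For $\beta>0$ we may assume $w\le n/2$, by complementing all words. Let $k=\lfloor\beta n\rfloor$, let $a$ be the smallest zero of $Q_{k+1}$, and put $G(d)=\sum_{i\le k}Q_i(a)Q_i(d)$. The zeros of the $Q_i$ are positive and interlace, so $Q_i(a)>0$ for $i\le k$, and $G$ is p.d. By the Christoffel--Darboux formula, $(a-d)G(d)$ is a multiple of $Q_{k+1}(d)$. Setting $d=0$ shows that the multiple is positive.

Take $F=G^2/\sum_{i\le k}Q_i(a)^2$. Then $F$ and $(a-d)F$ are p.d., and $F$ has $\mu$-mean $1$. The all-ones vector is thus an eigenvector of the matrix of $F$ with eigenvalue $\binom nw$, so $F-1$ is p.d. Lastly, $F\le F(0)$ by positive definiteness, and $F(0)\le\sum_{i\le k}Q_i(0)^2=\binom nk$ by Cauchy--Schwarz.
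\end{proof}

A \emph{partitioned code} is a code $\matd$ together with a partition of the coordinates into a fixed number of blocks $I_1,\ldots,I_K$, such that all words of $\matd$ have the same weight $w_b$ on $I_b$. The \emph{size} $\pi_b$ and \emph{density} $\lambda_b\in[0,1]$ of a block are given by $|I_b|/n\to\pi_b$ and $w_b/n\to\pi_b\lambda_b$. The density of a block of size $0$ is arbitrary. The \emph{profile} is the random variable equal to $\lambda_b$ with probability $\pi_b$.

We use two operations on partitioned codes. The first is the Elias--Bassalygo reduction.

\begin{lemma}[Splitting]\label{th:split}
Let $\matd$ be a partitioned code with profile $\Lambda$ and rate at least $r$. Take finite decompositions $\pi_b=\sum_i\pi_{bi}$ and $\pi_b\lambda_b=\sum_i\pi_{bi}\lambda_{bi}$, with $\pi_{bi}\ge0$ and $\lambda_{bi}\in[0,1]$. Let $\Lambda'$ equal $\lambda_{bi}$ with probability $\pi_{bi}$, and suppose that $r'=r-\EE h(\Lambda)+\EE h(\Lambda')>0$. Then the blocks can be subdivided so that a subcode of rate at least $r'$ is a partitioned code with sizes $\pi_{bi}$ and densities $\lambda_{bi}$.
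\end{lemma}
\begin{proof}
Write $w_b=\sum_iw_{bi}$ and $|I_b|-w_b=\sum_iz_{bi}$ with nonnegative integers $w_{bi}=n\pi_{bi}\lambda_{bi}+o(n)$ and $z_{bi}=n\pi_{bi}\bar\lambda_{bi}+o(n)$. Divide each $I_b$ at random into parts with $w_{bi}+z_{bi}$ elements. A given codeword has weights $w_{bi}$ on the parts with probability
$$ \prod_{b,i}\binom{w_{bi}+z_{bi}}{w_{bi}}\Big/\prod_b\binom{|I_b|}{w_b}=2^{n(\EE h(\Lambda')-\EE h(\Lambda))+o(n)} . $$
Some subdivision retains at least this fraction of $\matd$.
\end{proof}

The second operation selects a codeword. Delsarte's inequalities control only the mean distance on each block. To control all blocks for a single pair of codewords, we force concentration by adding a small external field, a device familiar from statistical mechanics.

\begin{lemma}[Selection]\label{th:pick}
Let $\eta\in[0,1)$, and let $\matd$ be a partitioned code with profile $\Lambda$ and rate at least $r>\EE\chi(\Lambda,\eta)$. There are $x\in\matd$, numbers $\theta_b\in[\eta,1]$, and a subcode $\matd'\subset\matd\setminus\{x\}$ of rate at least $r-\EE\chi(\Lambda,\eta)$ with the following property. The subcode $\matd'$ is a partitioned code for the blocks $\{i\in I_b:x(i)=v\}$, $v\in\{0,1\}$, and their densities are $\bar\theta_b\lambda_b+\theta_bv$.
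\end{lemma}
\begin{proof}
On each block take $a_b,F_b$ from Lemma~\ref{th:kernel}, with $\beta$ equal to the solution of \eqref{eq:chi} for $(\lambda_b,\eta)$. On blocks of size $0$ take $\beta=0$, and discard empty blocks. Let $d_b=d_b(x,x')$ be half the Hamming distance on $I_b$, and put $F=\prod_bF_b(d_b)$. Then
$$ \max F\le2^{n\EE\chi(\Lambda,\eta)+o(n)},\qquad a_b\le n\bar\eta\pi_b\lambda_b\bar\lambda_b+o(n). $$
For $t\in[0,\infty)^K$ define
$$ \Phi(t)=\sum_{x,x'\in\matd}F\cdot e^{\sum_bt_b(a_b-d_b)} . $$
The kernel $F-1$ is p.d., so $\Phi(0)\ge|\matd|^2$. The kernels $(a_b-d_b)F$ are p.d. So is $e^{-t_bd_b}$, which comes from a tensor power of a positive semidefinite $2\times2$ matrix. Hence all partial derivatives of $\Phi$ are nonnegative, and $\Phi(t)\ge|\matd|^2$.

Let $\PP_t$ be the distribution on $\matd^2$ proportional to the terms of $\Phi(t)$. Then
$$ \frac{\partial\ln\Phi}{\partial t_b}=a_b-\mathbb E_t[d_b]\in[0,n],\qquad\frac{\partial^2\ln\Phi}{\partial t_b^2}=\Var_t[d_b]. $$
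Integrating in $t_b$ shows that the average of $\Var_t[d_b]$ over the cube $[0,n^{-1/2}]^K$ is at most $n^{3/2}$. Fix $t$ in this cube with $\sum_b\Var_t[d_b]\le Kn^{3/2}$. By Chebyshev's inequality, with $\PP_t$-probability at least $\frac12$ we have
\begin{equation}\label{eq:allb}
d_b\le a_b+\sqrt{2K}\,n^{3/4}\qquad\text{for all }b .
\end{equation}
Each term of $\Phi(t)$ is at most $e^{\sqrt n}\max F$. So at least $|\matd|^22^{-n\EE\chi(\Lambda,\eta)-o(n)}$ pairs satisfy \eqref{eq:allb}.

The vector $(d_b)$ takes polynomially many values. We can therefore fix $x$ and a vector $(d_b)$ satisfying \eqref{eq:allb} so that the set $\matd'$ of words $x'\ne x$ at these distances from $x$ has the required rate. Inside $I_b$, each $x'\in\matd'$ has weight $d_b$ on the zeros of $x$ and weight $w_b-d_b$ on the ones of $x$. By \eqref{eq:allb}, $d_b/n\to\bar\theta_b\pi_b\lambda_b\bar\lambda_b$ for some $\theta_b\in[\eta,1]$. The two densities are then $\bar\theta_b\lambda_b$ and $1-\bar\theta_b\bar\lambda_b=\bar\theta_b\lambda_b+\theta_b$.
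\end{proof}

\begin{lemma}\label{th:conc}
The function $\lambda\mapsto\chi(\lambda,\eta)$ is concave on $[0,1]$. Moreover, as $\eta\to0$,
\begin{equation}\label{eq:cost}
\chi(\lambda,\eta)\le\chi(\tfrac12,\eta)=h\Big(\frac{1-\sqrt{1-\eta^2}}2\Big)=(1+o(1))\frac{\eta^2}2\log\frac1\eta .
\end{equation}
\end{lemma}
\begin{proof}
We have $\chi(\lambda,0)=0$, so let $\eta>0$. In terms of $v=\lambda\bar\lambda$ and $u=\beta'(1-\beta')$, equation \eqref{eq:chi} reads $v=u/(\eta-2\bar\eta\sqrt u)$. The right side is a series in the powers $u^{1+i/2}$, $i\ge0$, with positive coefficients, so it is increasing and convex. Thus $u$ is increasing and concave in $v$. Next, $h(\beta')$ is increasing and concave in $u$, because its derivative $\frac1z\log\frac{1+z}{1-z}$ is positive and increasing in $z=1-2\beta'$. Since $v$ is concave in $\lambda$, so is $\chi$. The maximum is at $v=\frac14$, where $u=\eta^2/4$.
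\end{proof}

The numbers $\theta_b$ in Lemma~\ref{th:pick} are not under our control. The next lemma shows that the worst case is $\theta_b=\eta$.

\begin{lemma}\label{th:urn}
Let $X_k\in\{0,1\}$ and $\Lambda_k\in[0,1]$ be adapted to a filtration $(\mathcal F_k)$, with $\Lambda_0=\Lambda$. Suppose that for $1\le k\le m$
\begin{equation}\label{eq:rec}
\PP[X_k=1\mid\mathcal F_{k-1}]=\Lambda_{k-1},\qquad\Lambda_k=\bar\Theta_k\Lambda_{k-1}+\Theta_kX_k,
\end{equation}
where $\Theta_k\in[\eta_k,1]$ is $\mathcal F_{k-1}$-measurable and $\eta_k$ is as in \eqref{eq:etak}. Then \eqref{eq:key} holds.
\end{lemma}
\begin{proof}
Consider first the process with $\Theta_k=\eta_k$ for all $k$, and call its outputs $Z_k$. The recursion gives
$$ \Lambda_k=\frac{\bar\eta\Lambda+\eta(Z_1+\cdots+Z_k)}{\bar\eta+k\eta}. $$
This is P\'olya's urn: $\Lambda_k$ is the posterior mean of $B_{\Lambda,\eta}$ after $k$ Bernoulli observations. So $Z$ has the law described in Lemma~\ref{th:key}.

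Let $V_k(s,\lambda)$ be the expectation of $\phi(s+\sum_{i>k}u_iZ_i)$ when this process is started at time $k$ from $\Lambda_k=\lambda$. Then $\Lambda_{i-1}$ is a convex combination of $\lambda,Z_{k+1},\ldots,Z_{i-1}$ with deterministic coefficients. So $Z_i$ can be generated either as a fresh Bernoulli$(\lambda)$ bit or as a copy of an earlier output, with probabilities that do not depend on $\lambda$. Consequently $V_k$ is a fixed mixture of functions $\EE\phi(s+\sum_lv_lY_l)$, with $v_l\ge0$ and $Y_l$ i.i.d.\ Bernoulli$(\lambda)$. The $\lambda$-derivative of such a function is
$$ \sum_l\EE\Big[\phi\Big(s+v_l+\sum_{i\ne l}v_iY_i\Big)-\phi\Big(s+\sum_{i\ne l}v_iY_i\Big)\Big]. $$
Since $\phi$ is concave, it follows that $V_k'\eqdef\partial V_k/\partial\lambda$ is nonincreasing in both $s$ and $\lambda$.

Now consider the function
$$ \theta\mapsto\lambda V_k(s+u_k,\lambda+\theta\bar\lambda)+\bar\lambda V_k(s,\lambda-\theta\lambda),\qquad 0\le\theta\le1 . $$
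It equals $V_{k-1}(s,\lambda)$ at $\theta=\eta_k$, and its derivative is
$$ \lambda\bar\lambda\big[V_k'(s+u_k,\lambda+\theta\bar\lambda)-V_k'(s,\lambda-\theta\lambda)\big]\le0 . $$
Hence $V_k(\sum_{i\le k}u_iX_i,\Lambda_k)$ is a supermartingale for every process satisfying \eqref{eq:rec}. Comparing its expectations at $k=m$ and $k=0$ gives \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{th:key}]
View $\matd$ as a partitioned code with one block. Lemma~\ref{th:split} gives a subcode with profile $\Lambda_0=\Lambda$ and rate greater than $\EE\chi_{m-1}(\Lambda,\eta)$. For $k=1,\ldots,m-1$ apply Lemma~\ref{th:pick} with parameter $\eta_k$. This yields a word $x_k$ and a new subcode, with profile $\Lambda_k$.

The successive partitions, with blocks weighted by their sizes, form a filtration $(\mathcal F_k)$, and the profiles form a martingale. By Lemma~\ref{th:conc} and Jensen's inequality, step $k$ lowers the rate by at most
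$$ \EE\chi(\Lambda_{k-1},\eta_k)\le\EE\chi(\Lambda,\eta_k). $$
So all the steps can be carried out, and the last subcode has positive rate. Let $x_m$ be any word in it, and let $\mathcal F_m$ be the last partition cut by $x_m$.

The words $x_1,\ldots,x_m$ are distinct. Let $X_k$ be the value of $x_k$ on a random block. Then \eqref{eq:rec} holds by Lemma~\ref{th:pick}, if for $k=m$ we define $\Lambda_m$ by taking $\Theta_m=\eta_m$. Lemma~\ref{th:urn} completes the proof.
\end{proof}

\subsection{Proof of Corollary~\ref{th:strict}}

We have $\EE B_{\lambda,\eta}^k=\prod_{i=0}^{k-1}\frac{\bar\eta\lambda+i\eta}{\bar\eta+i\eta}$. Hence for every polynomial $g$, uniformly in $\lambda$,
\begin{equation}\label{eq:taylor}
\EE g(B_{\lambda,\eta})=g(\lambda)+\frac\eta2\lambda\bar\lambda g''(\lambda)+O(\eta^2).
\end{equation}
If $g(\nu)=\EE\psi(W)$ with $W\sim\Bino(m,\nu)$, then
$$ g''(\nu)=m(m-1)\EE[\psi(V+2)-2\psi(V+1)+\psi(V)],\qquad V\sim\Bino(m-2,\nu). $$
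This is negative on $(0,1)$ whenever $\psi$ is concave and not affine on $\{0,\ldots,m\}$. So on $(0,1)$ we have $p_L''<0$, and $g_j''<0$ for $j<L$. The remaining function is $g_L(\nu)=\nu/2$.

\emph{Comparison with \eqref{eq:blin}.} Let $\lambda_0=\delta_{GV}(R)$ and $\lambda=\lambda_0+\eta^{3/2}$. By \eqref{eq:cost}, the hypothesis of Theorem~\ref{th:main}(a) holds for small $\eta>0$. By \eqref{eq:taylor}, for small $\eta$ the resulting bound is
$$ p_L(\lambda_0)+\frac\eta2\lambda_0\bar\lambda_0p_L''(\lambda_0)+O(\eta^{3/2})<p_L(\lambda_0). $$

\emph{Comparison with \eqref{eq:pol}.} The function $E_\beta(\xi)$ is jointly continuous, with $\frac{\partial}{\partial\xi}E_\beta=\log\frac{1-\omega}{1+\omega}$, $E_\beta(0)=h(\beta)$ and $2E_\beta(\delta_\beta)=1+h(\beta)-h(\delta_\beta)$. In particular $r_\beta(\xi)>0$ for $\xi>0$. Also
\begin{equation}\label{eq:drho}
\frac{\partial}{\partial\rho}\EE h(\Lambda_{\xi,\rho})=\xi\bar\xi\big(h'(\xi+\rho\bar\xi)-h'(\xi\bar\rho)\big)<0\qquad(0<\xi,\rho<1).
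\end{equation}
So for $\xi>0$ the solution $\rho(\xi)$ is positive and continuous in $(\beta,\xi)$. The function $M(\xi)\eqdef\max_j\EE g_j(\Lambda_{\xi,\rho(\xi)})$ is then jointly continuous, including at $\xi=0$ because $0\le M(\xi)\le\xi$. Thus $P_\beta$ is continuous, and we fix a $\beta$ that minimizes it.

If $P_\beta\ge\lambda_0$, then $P_\beta\ge p_L(\lambda_0)$ and the first comparison suffices. So assume $P_\beta<\lambda_0$. We claim that
\begin{equation}\label{eq:notL}
P_\beta>\delta_\beta/2 .
\end{equation}
Take $\xi=\delta_\beta>0$, and let $a_1\ge a_2$ be the two values of $\Lambda=\Lambda_{\xi,\rho(\xi)}$. They satisfy $\bar\xi a_2=\xi\bar a_1$, so $a_2\le\min(a_1,\bar a_1)$. Since $r_\beta(\delta_\beta)=h(\delta_\beta)-1+R$, Jensen's inequality gives
$$ h(\lambda_0)=\xi h(\bar a_1)+\bar\xi h(a_2)\le h(2\xi\bar a_1). $$
Hence $2\xi\bar a_1\ge\lambda_0>P_\beta\ge\EE g_L(\Lambda)=\xi/2$, that is, $a_1<\frac34$. Treating the cases $a_1\le\frac12$ and $a_1>\frac12$ separately, we get
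$$ \EE\Lambda^L\le\EE\Lambda^3=\xi(a_1^3+\bar a_1a_2^2)\le\tfrac7{16}\xi . $$
Since $g_{L-2}(\nu)=\frac{L\nu-2\nu^L}{2L-2}$, this gives $\EE g_{L-2}(\Lambda)>\xi/2$, which proves \eqref{eq:notL}.

Fix $P'\in(\delta_\beta/2,P_\beta)$ and let $\Xi=\{\xi:M(\xi)\ge P'\}$. For $\xi\notin\Xi$, the choice $\eta=0$, $\Lambda=\Lambda_{\xi,\rho(\xi)}$ shows that the infimum in \eqref{eq:mainb} is less than $P'$.

The set $\Xi$ is compact. It contains no point with $\xi=0$ or $\rho(\xi)=1$, since $M(\xi)=\xi/2$ at such points. So $\xi$, $\rho(\xi)$ and $1-\rho(\xi)$ are bounded away from zero on $\Xi$. For $\xi\in\Xi$ take $\Lambda=\Lambda_{\xi,\rho(\xi)-\eta^{3/2}}$. By \eqref{eq:cost} and \eqref{eq:drho}, condition \eqref{eq:budget} holds on all of $\Xi$ once $\eta$ is small. By \eqref{eq:taylor} there is $c>0$ such that, uniformly on $\Xi$,
$$ \EE g_j(B_{\Lambda,\eta})\le P_\beta-c\eta+O(\eta^{3/2})\quad(j<L),\qquad\EE g_L(B_{\Lambda,\eta})=\xi/2<P'. $$
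Fixing a small $\eta>0$ shows that the right side of \eqref{eq:mainb} is less than $P_\beta$.\qed

\subsection{Proof of Corollary~\ref{th:slope}}

Differentiating \eqref{eq:blin} gives $-\frac18p_L''(\frac12)=\frac14\sum_{i=0}^{\ell-1}\binom{2i}i4^{-i}=c_L$. Apply Theorem~\ref{th:main}(a) with $\lambda=\frac12$, $\eta=\epsilon/c_L+\epsilon^{3/2}$ and $R=\chi_L(\frac12,\eta)$. By \eqref{eq:taylor}, for small $\epsilon$
$$ \tau_L^*(R)\le\tau_L^0-c_L\eta+O(\eta^2)<\tau_L^0-\epsilon . $$
Hence $R_L^*(\tau_L^0-\epsilon)\le R$, and $R=(L+o(1))\frac{\eta^2}2\log\frac1\eta$ by \eqref{eq:cost}.\qed

\subsection{Proof of Theorem~\ref{th:large}}

Guruswami and Narayanan~\cite{GN14} bound the average radius by moving the center toward one designated codeword. We move it toward a whole group of codewords, by flipping coordinates on which all of them disagree with it. We then repeat this with new groups and geometrically shorter moves, so that the later moves do not undo the gain of an earlier group.

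Let $\kappa=h'(\tau)=\log\frac{\bar\tau}\tau$ and $J=\lfloor\sqrt L\rfloor+1$, and put
$$ C=\frac{2\log e}{\tau^2\bar\tau(1-2\tau)^2},\qquad A=\frac1J\min\Big\{\frac{\tau(1-2\tau)}2,\frac\kappa{5C}\Big\},\qquad t_j=A\tau^{J+j}. $$
Suppose that $\tau_L(\matc)\ge\tau$ and that $\matc$ has rate at least $1-h(\tau)-\kappa t_J/2$. We will reach a contradiction. This proves the theorem, because $t_J=A\tau^{2J}$ and $J\le\sqrt L+1$.

For $j=0,\ldots,J$ we construct a center $y_j$ and disjoint sets $T_j,\matd_j\subset\matc$ with the following properties.
\begin{enumerate}
\item $|T_j|=j^2$, and each word of $T_j$ is within relative distance $\tau-\frac{t_j}{1-2\tau}+o(1)$ of $y_j$.
\item $\matd_j$ lies on a sphere around $y_j$ of limiting relative radius $\nu_j\le\tau+t_j$, and has rate at least
$$ r_j\eqdef\kappa(t_j-t_J/2)-C(j+1)t_0^2 . $$
\end{enumerate}
Since $J^2\ge L+1$, the first property for $j=J$ is the desired contradiction. Note that $r_j\ge t_J(\kappa/2-2JCA)>0$, because $t_0^2=At_J$. We will use the bound $D(a\|b)\le\frac{(a-b)^2}{b\bar b}\log e$.

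For $j=0$ take $T_0=\emptyset$, and average over all centers of spheres of radius $\lfloor(\tau+t_0)n\rfloor$. The rate is as required because
$$ h(\tau+t_0)-h(\tau)=\kappa t_0-D(\tau+t_0\|\tau)\ge\kappa t_0-Ct_0^2 . $$

Now let $j<J$, and translate so that $y_j=0$. We have $\nu_j\ge\tau$, since $\matd_j$ has positive rate and $\tau_L(\matc)\ge\tau$. Apply Lemma~\ref{th:pick} to $\matd_j$ with $\eta=0$, a total of $2j+1$ times. This costs no rate. Add the $2j+1$ selected words to $T_j$ to form $T_{j+1}$.

Let $I$ be the block on which all the selected words equal $1$. In Lemma~\ref{th:pick}, the density on the ones of the selected word is at least the density of the parent block. Hence $I$ has density $\lambda\ge\tau$ and size $\pi\ge\tau^{2j+1}$. Put
$$ f=\frac{t_j-t_{j+1}}{1-2\tau},\qquad\lambda'=\max(\lambda,\bar\tau),\qquad\lambda''=\lambda-\frac{f(\lambda'-\lambda)}{\pi-f}. $$
Since $j<J$, we have $f/\pi\le A/(1-2\tau)\le\tau/2$, and so $\lambda''\in[0,1]$. By Lemma~\ref{th:split}, divide $I$ into a block $I'$ of size $f$ and density $\lambda'$, and a block of size $\pi-f$ and density $\lambda''$. The loss in rate is
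$$ \pi h(\lambda)-fh(\lambda')-(\pi-f)h(\lambda'')=fD(\lambda'\|\lambda)+(\pi-f)D(\lambda''\|\lambda). $$
This is zero if $\lambda\ge\bar\tau$. Otherwise $\tau\le\lambda<\bar\tau$, and the loss is at most
$$ fD(\bar\tau\|\tau)+\frac{2f^2\log e}{\pi\tau\bar\tau}\le\kappa(t_j-t_{j+1})+Ct_j^2\tau^{-2j}=r_j-r_{j+1}, $$
where we used $D(\bar\tau\|\tau)=(1-2\tau)\kappa$ and $t_j=\tau^jt_0$. Let $\matd_{j+1}$ be the resulting subcode, and let $y_{j+1}$ be the indicator of $I'$.

It remains to check the limiting relative distances to $y_{j+1}$. For the words of $\matd_{j+1}$ the distance is
$$ \nu_j-f(2\lambda'-1)\le\tau+t_j-f(1-2\tau)=\tau+t_{j+1}. $$
For the words of $T_j$ it is at most $\tau-\frac{t_j}{1-2\tau}+f=\tau-\frac{t_{j+1}}{1-2\tau}$. The newly selected words equal $1$ on $I'$, so for them it is
$$ \nu_j-f\le\tau+\frac{t_{j+1}-2\tau t_j}{1-2\tau}=\tau-\frac{t_{j+1}}{1-2\tau}. $$
This completes the induction.\qed

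\subsection{Proof of Theorem~\ref{th:avg}}

As in~\cite{GN14}, the list will consist of one codeword close to the center and $L$ codewords at distance about $\lambda_0n$. The difference is that the first codeword gains a constant in relative distance, at no cost in rate.

Fix a pair $(\alpha,\beta)$ admissible in \eqref{eq:lp2}, and let $\delta=2\Delta(\alpha,\beta)<\frac12$. The Gilbert--Varshamov and MRRW bounds give $\delta\ge\lambda_0$. Let $\matc$ have rate at least $R$, and let the least relative average radius of its $(L+1)$-subsets tend to $\tau$. To prove \eqref{eq:avg} it suffices to show that
\begin{equation}\label{eq:avg3}
(L+1)\tau\le L\lambda_0+\frac{\delta-\lambda_0}{1-2\lambda_0}.
\end{equation}
We may assume $(L+1)\tau>L\lambda_0$. Fix $\lambda_1$ with $\lambda_0<\lambda_1<\frac{L+1}L\tau$. For large $n$, no codeword has $L$ others within distance $\lambda_1n$, since these $L+1$ words would have average radius at most $\frac{L}{L+1}\lambda_1n$. Passing greedily to a subcode of size at least $|\matc|/L$, we may assume that the minimum distance of $\matc$ exceeds $\lambda_1n$.

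We next find a component of the distance distribution that is at least binomial. Estimates of this kind are due to~\cite{KL95,Lit99}; we include the short derivation. Let $w=\lfloor\alpha n\rfloor$, $N=\binom nw$ and $\gamma=2^{-n}|\matc|$. Let $b_d$ be the fraction of the sphere of radius $2d$ around a codeword that is occupied by $\matc$, averaged over the codewords. Take $a,F$ from Lemma~\ref{th:kernel} for $(\alpha,\beta)$. Since $(a+1-d)F-1$ is p.d., every $\matd\subset S_w^n$ satisfies
$$ |\matd|^2\le\sum_{x,x'\in\matd}(a+1-d)F(d)\le(n+1)\sum_{x,x'\in\matd:\ d\le a+1}F(d). $$
Let $\matd$ be the intersection of $S_w^n$ with the image of $\matc$ under a uniformly random isometry of $\FF_2^n$. Then $\EE|\matd|^2\ge(\gamma N)^2$, and the expected number of ordered pairs at distance $2d$ is $N^2\mu(d)\gamma b_d$. Separating the term $d=0$ and using $\sum_d\mu(d)F(d)=1$, we get
$$ \frac\gamma{n+1}\le\frac{2^{nh(\beta)}}N+\max_{1\le d\le a+1}b_d . $$
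The first term on the right is exponentially smaller than $\gamma$, because $h(\beta)-h(\alpha)<R-1$. So $b_d\ge2^{-nh(\lambda_0)-o(n)}$ for some $d\in[1,a+1]$, and $2d/n\to\xi\in[\lambda_1,\delta]$. After a translation, $0\in\matc$ and $\matc\cap S^n_{2d}$ has rate at least $h(\xi)-h(\lambda_0)$.

Fix $\lambda\in(\lambda_0,\lambda_1)$ and put $f=\frac{\xi-\lambda}{1-2\lambda}$. Apply Lemma~\ref{th:split} to this subcode, with one block of size $f$ and density $\bar\lambda$, and one of size $\bar f$ and density $\lambda$. The remaining rate is at least $h(\lambda)-h(\lambda_0)>0$. The indicator of the first block is at relative distance $\lambda+o(1)$ from all the remaining words, and at relative distance $f+o(1)$ from the codeword $0$. Hence
$$ (L+1)\tau\le L\lambda+\frac{\delta-\lambda}{1-2\lambda}, $$
and letting $\lambda\to\lambda_0$ gives \eqref{eq:avg3}.

To see that the numerator in \eqref{eq:avg} is positive, take $\alpha=\lambda_0+\beta^{3/4}$. For small $\beta$ this pair is admissible, and
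$$ 2\Delta(\alpha,\beta)=2\lambda_0\bar\lambda_0(1-2\sqrt\beta)+O(\beta^{3/4})<2\lambda_0\bar\lambda_0 . $$
The same pair remains admissible at nearby rates. So for each $\tau\in(0,\frac12)$ there is $c'\in(0,\frac12-\tau)$ such that $\tau_L^{av}(1-h(\lambda_0))\le\lambda_0-\frac{c'}{L+1}$ for all $\lambda_0\in[\tau,\tau+c']$ and all $L$. Taking $\lambda_0=\tau+\frac{c'}{2(L+1)}$ gives $R_L^{av}(\tau)\le1-h(\lambda_0)$, and the left inequality in \eqref{eq:avg2} follows.\qed

\subsection{A limitation of the method}\label{sec:limit}

Given $x_1,\ldots,x_{k-1}$, the words $x_k$ that complete a prescribed joint type number $2^{nH(X_k|X^{k-1})+o(n)}$, where $X^{k-1}=(X_1,\ldots,X_{k-1})$. A random code of rate $R$ typically contains none of them unless $H(X_k|X^{k-1})\ge1-R$. One therefore expects an argument that selects codewords one at a time to produce only types satisfying these inequalities. For such types the order in Theorem~\ref{th:large} cannot be improved. The following lemma concerns joint types only, and does not assert that codes with such short lists exist.

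\begin{lemma}
Fix $\tau\in(0,\frac12)$. Suppose that binary random variables $Y,X_1,\ldots,X_m$ satisfy $\PP[X_k\ne Y]\le\tau$ and $H(X_k|X^{k-1})\ge h(\tau)+\epsilon$ for all $k$. Then $m=O(\log^2\frac1\epsilon)$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
Fix $k$, and let $\hat Y$ be the most likely value of $Y$ given $X^{k-1}$. Conditionally on $X^{k-1}$, put
$$ q=\PP[Y\ne\hat Y]\le\tfrac12,\qquad\lambda=\PP[X_k\ne\hat Y],\qquad a=\PP[X_k\ne\hat Y\mid Y\ne\hat Y]. $$
With $\kappa=h'(\tau)$ we have $\PP[X_k\ne Y]=\EE[\lambda-q(2a-1)]$ and $h(\lambda)=h(\tau)+\kappa(\lambda-\tau)-D(\lambda\|\tau)$. The hypotheses then give
$$ \epsilon\le\EE[\kappa q(2a-1)-2qD(\lambda\|\tau)]\le2\kappa\EE[q(a-\lambda)]-(1-2\tau)^2\EE q . $$
The second step uses $\kappa(2\lambda-1)=D(\lambda\|\tau)-D(\lambda\|\bar\tau)$ and $D(\lambda\|\tau)+D(\lambda\|\bar\tau)\ge(1-2\tau)^2$.

It follows that $\EE q\ge\epsilon/(2\kappa)$. By Cauchy--Schwarz it also follows that $\EE[q(a-\lambda)^2]\ge c\,\EE q$ for some $c=c(\tau)>0$. Let $H_k=H(Y|X^k)$. By Pinsker's inequality,
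$$ H_{k-1}-H_k=I(X_k;Y|X^{k-1})\ge\EE[qD(a\|\lambda)]\ge c\,\EE q . $$
On the other hand,
$$ \frac\epsilon{2\kappa}\le\EE q\le H_{k-1}\le h(\EE q)\le\EE q\cdot\log\frac{2e\kappa}\epsilon . $$
So $H_k\le(1-c/\log\frac{2e\kappa}\epsilon)H_{k-1}$ for every $k$. Since $H_0\le1$ and $H_{m-1}\ge\epsilon/(2\kappa)$, the bound on $m$ follows.
\end{proof}

\end{document}
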